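\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Density of hyperbolicity in the exponential family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Density of hyperbolicity in the complex family $\lambda e^z$ is a long-standing conjecture. It reduces to the absence of invariant line fields on the Julia set, which has been known only under additional dynamical hypotheses.

We show that no exponential map carries an invariant line field on its Julia set, and thereby prove the conjecture. In particular, the parameters whose Julia set is the whole plane form a nowhere dense set. The proof uses hyperbolic area to count the singular values of the iterates.
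\end{abstract}
\maketitle

\section{Introduction and main results}

The maps $E_\lambda(z)=\lambda e^z$, $\lambda\in\C\setminus\{0\}$, form the simplest parameter space of transcendental dynamics. Such a map is \emph{hyperbolic} if it has an attracting cycle. This is an open condition, and it forces the Julia set to have zero area \cite{McM87,EL92}. At the other extreme, Misiurewicz \cite{Mis81} proved that $\J(E_1)=\C$.

Huang and Yao \cite{HY} recently studied, for non-autonomous iteration with real parameters, when the Julia set is the plane and how its typical orbits behave. They recall the link between such questions and invariant line fields. For complex parameters, two basic questions have remained open even in the autonomous case.
\begin{enumerate}[(I)]
\item \emph{Can the Julia set be the whole plane for an open set of parameters?}
\item \emph{Can the Julia set carry an invariant line field?}
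\end{enumerate}
An \emph{invariant line field} of $f$ on a set $X$ is a measurable function $\mu$ such that $|\mu|=1$ on a subset of $X$ of positive area, $\mu=0$ elsewhere, and
\[
f^*\mu:=(\mu\circ f)\,\overline{f'}/f'=\mu\quad\text{almost everywhere}.
\]
A negative answer to (I) is equivalent to the conjecture that hyperbolic maps are dense; see \cite{EL92} and \cite[Conjecture 1]{RS08}. A negative answer to (II) is also conjectured; see \cite[Section 8.6]{BR}.

Devaney \cite{Dev85} showed that $e^z$ is structurally unstable, and Ghys, Goldberg and Sullivan \cite{GGS85} showed that it has no quasiconformal deformations. The general results on (II) give the following.

\begin{mainthm}[\cite{Rem09}, Theorem 1.2; \cite{RvS11}, Theorems 1.1 and 1.3]
An exponential map has no invariant line field on its escaping set. It has none on its Julia set if its singular orbit is bounded, or if its radial Julia set has positive area.
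\end{mainthm}

Urba\'nski and Zdunik \cite{UZ07} treated maps satisfying a Collet--Eckmann condition, and Benini \cite{Ben15} obtained rigidity results for non-recurrent maps. Concerning (I), Aspenberg and Cui proved the next theorem.

\begin{mainthm}[\cite{AC}, Theorem 2]
If $0\in\J(E_\lambda)$ and the orbit of $0$ does not accumulate at $0$, then $E_\lambda$ is a limit of hyperbolic exponential maps.
\end{mainthm}

Density of hyperbolicity is also known in several \emph{real} transcendental families \cite{RvS15}. Our main result answers (II) without any dynamical hypothesis.

\begin{theorem}\label{thm-main}
No exponential map carries an invariant line field on its Julia set.
\end{theorem}

This settles (I) as well.

\begin{corollary}\label{cor-main}
The set of $\lambda\in\C\setminus\{0\}$ for which $E_\lambda$ is hyperbolic is open and dense. In particular, $\{\lambda:\J(E_\lambda)=\C\}$ is nowhere dense.
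\end{corollary}
\begin{proof}
Suppose that a disk $U$ consists of non-hyperbolic parameters. By the structural stability theorem of Eremenko and Lyubich \cite{EL92}, the maps that are quasiconformally conjugate to all nearby maps are dense. After shrinking $U$, all maps in $U$ are therefore quasiconformally conjugate. In a non-hyperbolic stable component all cycles are repelling \cite[Section 1]{RS08}. There are no wandering or Baker domains \cite{EL92}, so the Julia sets equal $\C$.

The Beltrami coefficient $\nu$ of a conjugacy is invariant. It must vanish, since otherwise $\nu/|\nu|$ on $\{\nu\ne0\}$ would contradict Theorem \ref{thm-main}. The conjugacies are thus affine. This is impossible, because distinct maps $E_\lambda$ are not affinely conjugate.
\end{proof}

\begin{remark}
We make no claim about the area of the bifurcation locus or about triviality of fibers \cite{RS08}. The proof uses that iterates commute, so it does not apply to non-autonomous sequences.
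\end{remark}

The idea is that an $m$-th iterate has at most $m$ singular values, whose complement has hyperbolic area at most $2\pi m$. If $m$ images of a small disk do not nearly repeat, then one of them sees few singular values. We show that this is incompatible with an almost constant line field. The images must therefore repeat, which produces an iterate close to the identity. A second area estimate shows that each such iterate produces another at a smaller scale, and this leads to a contradiction.

Magnifying a line field at a Lebesgue point is a method of Sullivan \cite{Sul81} and McMullen \cite{McM94}. Lemma \ref{lem-count} is a variant of a lemma of Benjamini and Schramm \cite{BS01} on finite planar sets. Limits of iterates with few singular values were studied by Epstein \cite{Eps93}. Estimate \eqref{eq-return} is of the type used in \cite{LPS16}, and Lemma \ref{lem-fatou} is the usual construction of Fatou coordinates \cite{Shi00}.

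\textbf{Structure of the article.} Section \ref{sec:cover} contains a counting lemma and a normality criterion. Section \ref{sec:orbit} uses them to find iterates close to the identity along a typical orbit. In Section \ref{sec:main} we deduce Theorem \ref{thm-main} from a key statement, Theorem \ref{thm-key}. Section \ref{sec:chart} provides the estimates for that statement, which is proved in Section \ref{sec:key}. Two elementary lemmas are placed in the appendix.

\textbf{Some notations.} We work with $f(z)=e^z+c$, which is conjugate to $E_\lambda$ for $\lambda=e^c$. We put
\[
\J=\J(f),\qquad \xi_j=f^j(c),\qquad P_m=\{\xi_0,\dots,\xi_{m-1}\}.
\]
Hyperbolic Julia sets have zero area. We therefore assume throughout, for a contradiction, that \emph{$f$ has no attracting cycle and $\mu$ is an invariant line field on $\J$}.

We write $D(z,r)$ for a Euclidean disk and $Sg$ for the Schwarzian derivative. The letter $\kappa$ denotes a constant of modulus one. Holomorphic maps converge locally uniformly, and line fields converge in $L^1_{\rm loc}$. If $\nu_n\to\nu$ and $g_n\to g$ with $g$ non-constant, then $g_n^*\nu_n\to g^*\nu$. In limiting arguments we pass to subsequences freely.

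\section{Covering properties of exponential maps}\label{sec:cover}

We use the following standard facts.
\begin{enumerate}[(C1)]
\item The map $f^m$ is locally univalent, and it is a covering over $\C\setminus P_m$.
\item If an open set $U$ meets $\J$, then $f^m(U)$ eventually contains any given compact subset of $\C\setminus\{c\}$. Hence $f^m$ is not injective on $U$ for large $m$. This holds uniformly for disks of a fixed radius centered in a compact subset of $\J$.
\item If $f^m$ maps a Jordan curve into a circle, then it maps the interior conformally onto the disk, since the restriction is proper and has no critical points. In particular, a single-valued inverse branch on a round annulus extends univalently across the hole.
\end{enumerate}
For a finite set $Q$ with at least two points, let $\rho_Q$ be the hyperbolic density of $\C\setminus Q$. The Gauss--Bonnet formula and comparison with $\C\setminus\{a,b\}$ give
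\begin{equation}\label{eq-hyp}
\int_\C\rho_Q^2\le 2\pi\,\#Q,\qquad
\rho_Q(z)\ge\frac{1}{C(T)|a-b|}
\end{equation}
whenever $a,b\in Q$ are distinct and $|z-a|\le T|a-b|$.

A \emph{frame} is a pair $(z,\sigma)\in\C\times(\C\setminus\{0\})$. A family of frames $(z_j,\sigma_j)$ has \emph{multiplicity at most $M$} if, for all $z\in\C$ and $r>0$, at most $M$ indices satisfy $r\le|\sigma_j|\le2r$ and $|z_j-z|\le2r$. The \emph{limit set} of a sequence of sets $Z_n\subset\C$ is the closed set $\bigcap_N\overline{\bigcup_{n\ge N}Z_n}$.

\begin{lemma}[Counting lemma]\label{lem-count}
For each $n$, let $(z_j,\sigma_j)_{j\in I_n}$ be a non-empty finite family of frames of multiplicity at most $M$. For $l\ge1$, let $Q_{n,l}$ be sets with $\#Q_{n,l}\le C_l\,\#I_n$. Then there are $j_n\in I_n$ and a subsequence along which, for every $l$, the limit set of $(Q_{n,l}-z_{j_n})/\sigma_{j_n}$ is countable.
\end{lemma}
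\begin{proof}
Fix disks $U,U'$ with disjoint closures. For a finite set $Q$, let $I(Q,t)$ be the set of $j\in I_n$ such that $U$ and $U'$ each contain at least $t$ points of $(Q-z_j)/\sigma_j$.

If $j\in I(Q,1)$, then $|\sigma_j|^{-1}\le C\rho_Q$ on $D(z_j,|\sigma_j|)$ by \eqref{eq-hyp}. Summing over dyadic ranges of $|\sigma_j|$ gives
\[
\sum_{j\in I(Q,1)}|\sigma_j|^{-2}\mathbf 1_{D(z_j,|\sigma_j|)}\le C'M\rho_Q^2 .
\]
Integration yields $\#I(Q,1)\le C''\#Q$, where $C''$ depends only on $U,U',M$.

Form a random subset $Q'$ by keeping each point of $Q$ independently with probability $1/t$. Each $j\in I(Q,t)$ lies in $I(Q',1)$ with probability at least $(1-1/e)^2>1/4$. Taking expectations,
\[
\#I(Q,t)\le4C''\#Q/t .
\]

Enumerate the triples $(U,U',l)$ in which the disks have rational centers and radii. For the $i$-th triple choose $t_i$, independent of $n$, so that $\#I(Q_{n,l},t_i)\le2^{-i-1}\#I_n$. Choose $j_n$ outside all these sets. Pass to a subsequence along which, for each $l$, the rescaled sets converge as closed subsets of $\C$, and their cardinalities in each rational disk converge in $[0,\infty]$.

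By the choice of $j_n$, for each $l$ there is at most one point all of whose rational neighborhoods have cardinalities tending to infinity. Away from that point the limit set is locally finite.
\end{proof}

\begin{lemma}[Normality lemma]\label{lem-normal}
Let $D=D(0,K)$ with $K>1$, and let $\phi_n$ be univalent on $D$ with $\phi_n^*\mu\to\kappa$. Let $\Phi_n=A_n\circ f^{m_n}\circ\phi_n$, where $A_n$ is affine, $\Phi_n(0)=0$ and $\Phi_n'(0)=1$. Suppose that $\Phi_n$ is univalent on $D(0,1)$ and that the limit set $Z$ of $A_n(P_{m_n})$ is countable.

Then a subsequence of $\Phi_n$ converges on $D$ to a locally univalent map $\Phi$. Every holomorphic germ $\gamma$ with $\Phi\circ\gamma=\Phi$ is affine.
\end{lemma}
\begin{proof}
We may assume that on each rational disk in $D$ either the sequence converges to a holomorphic function or no subsequence does. Let $\Omega$ be the component containing $0$ of the union of the disks of the first kind, and let $\Phi$ be the limit on $\Omega$. It is locally univalent by Hurwitz's theorem. By the maximum principle,
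\begin{equation}\label{eq-fill}
\text{the interior of any circle in $\Omega$ lies in $\Omega$.}
\end{equation}
A germ $\gamma$ between points of $\Omega$ with $\Phi\circ\gamma=\Phi$ is a limit of germs $\gamma_n$ with $\Phi_n\circ\gamma_n=\Phi_n$. These preserve $\phi_n^*\mu$, so $\gamma^*\kappa=\kappa$. Hence $\gamma'$ is real and $\gamma$ is affine. It remains to prove that $\Omega=D$.

\emph{Step 1: inverse branches.} Choose affine maps $B_n$ so that $B_n\circ\phi_n$ converges to a univalent map $\phi$. Let $V$ be a disk with $\overline V\cap Z=\emptyset$, and let $w\in\Omega$ satisfy $\Phi(w)\in V$. Use the local inverses of $\Phi_n$ with values near $w$. By (C1), the germs $B_n\circ\phi_n\circ\Phi_n^{-1}$ extend univalently to $V$ for large $n$. By Koebe's theorem they converge to a univalent map $h$ on $V$.

Let $V'$ be the component of $h^{-1}(\phi(D))$ containing $\Phi(w)$. On $V'$ the map $g=\phi^{-1}\circ h$ is a limit of inverse branches of $\Phi_n$. Therefore
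\begin{equation}\label{eq-lift}
g(V')\subset\Omega,\qquad \Phi\circ g=\id .
\end{equation}

\emph{Step 2: continuation.} Let $\gamma$ be affine, and suppose that $\Phi\circ\gamma=\Phi$ near $w$, where $w,\gamma(w)\in\Omega$. Let $\Omega'$ be the component of $\Omega\cap\gamma^{-1}(D)$ containing $w$. We claim that $\gamma(\Omega')\subset\Omega$ and $\Phi\circ\gamma=\Phi$ on $\Omega'$.

The set $\Omega''=\Omega'\setminus\Phi^{-1}(Z)$ is connected, because $\Phi^{-1}(Z)$ is countable. Let $z\in\Omega''$ be a limit of points near which the claim holds. Take a small disk $V$ about $\Phi(z)$ with a local inverse $g_0:V\to\Omega''$ through $z$. Apply Step 1 at the $\gamma$-image of one of those points in $g_0(V)$. The identity theorem gives $h=\phi\circ\gamma\circ g_0$ on $V$. So $V'=V$, and the claim holds near $z$ by \eqref{eq-lift}. It therefore holds on $\Omega''$, and on $\Omega'$ by \eqref{eq-fill}.

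\emph{Step 3: contractions.} Let $U\Subset D$ be a disk centered at a point $w_0\in\partial\Omega$. We claim that some affine map $\gamma$ satisfies
\begin{equation}\label{eq-contr}
\gamma(D)\subset U,\qquad\gamma(\Omega)\subset\Omega,\qquad\Phi\circ\gamma=\Phi\ \text{ on }\Omega .
\end{equation}
Suppose first that all cluster values of $\Phi$ on $U\cap\partial\Omega$ lie in $Z\cup\{\infty\}$. Choose a M\"obius map $M$ sending this set to a compact set $\{a_1,a_2,\dots\}\subset\C$. Near $w_0$, consider the function equal to $\sum_i2^{-i}\log|M\circ\Phi-a_i|$ on $\Omega$ and to $-\infty$ off $\Omega$. It is subharmonic and not identically $-\infty$. The complement of $\Omega$ is thus polar near $w_0$, so some small circle about $w_0$ lies in $\Omega$. This contradicts \eqref{eq-fill}.

Hence there are $w_i\in\Omega$ with $w_i\to w_*\in U\cap\partial\Omega$ and $\Phi(w_i)\to v\in\C\setminus Z$. Apply Step 1 at $w_i$ with a fixed disk $V$ about $v$, obtaining maps $h_i$ and $g_i$. We have $h_i'(\Phi(w_i))\to0$, since otherwise Koebe's one-quarter theorem and \eqref{eq-lift} would give $w_*\in\Omega$. So on a smaller disk about $v$ the maps $g_i$ are eventually defined and converge to $w_*$. For a fixed large $i$, the germs $g_j\circ g_i^{-1}$ preserve $\Phi$, are affine, and tend to the constant $w_*$ as $j\to\infty$. Step 2 now gives \eqref{eq-contr}.

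\emph{Step 4: conclusion.} Suppose that $\Omega\ne D$. By \eqref{eq-fill}, $\partial\Omega\cap D$ has at least two points. Step 3 gives contractions $\gamma_1,\gamma_2$ for disjoint disks $U_1,U_2$. The maps $\gamma_1^l\gamma_1\gamma_2$ and $\gamma_1^l\gamma_2\gamma_1$ are distinct and have the same derivative. They differ by a constant $t_l\neq0$, and $t_l\to0$. Thus $\Phi(z+t_l)=\Phi(z)$ near $\gamma_1^{l+1}\gamma_2(0)$.

Let $\alpha_i$ be a path in $\Omega$ from $0$ to $\gamma_i(0)$. Concatenating images of these paths joins $0$ to $\gamma_1^{l+1}\gamma_2(0)$ in $\Omega$, within the fixed compact set $\alpha_1\cup\alpha_2\cup\overline{U_1}\cup\overline{U_2}\subset D$. For large $l$, Step 2 gives $\Phi(t_l)=\Phi(0)$. This contradicts local injectivity.
\end{proof}

\section{A typical trajectory in the support of the line field}\label{sec:orbit}

An \emph{$L$-chart of period $q\ge1$ at $y$} is a univalent map $\psi:D(0,L)\to\C$ with $\psi(0)=y$ and
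\[
\psi(w+1)=f^q(\psi(w))
\]
wherever both sides are defined. It is \emph{$(\epsilon,s)$-flat} if $s\ge10^4L|\psi'(0)|$ and, for some $\kappa$,
\[
\int_{D(y,r)}|\mu-\kappa|\le\epsilon r^2\qquad\text{for all }0<r\le s .
\]
By Koebe's theorem, $\psi(D(0,0.99L))\subset D(y,10^4L|\psi'(0)|)$. The aim of this section is the following.

\begin{proposition}\label{pro-chart}
For all large $L$ and all $\epsilon>0$, there are $s>0$ and an $(\epsilon,s)$-flat $L$-chart at a non-periodic point.
\end{proposition}

Fix a Lebesgue point $x$ of $\mu$ that is not preperiodic and has $|\mu(x)|=1$. Put $x_k=f^k(x)$. Let $r_k$ be the largest radius such that $f^k$ is univalent on $D(x,r_k)$. Then $r_0=\infty$, $r_1=\pi$, and $r_k$ decreases to $0$ by (C2). For $k\ge1$, set
\[
\Psi_k(w)=\frac{f^k(x+r_kw)-x_k}{r_k(f^k)'(x)},\qquad i(k)=\max\{i:r_i\ge2r_k\}.
\]
Call $k$ \emph{$\delta$-folded} if, for some $a$ with $|a|=\pi$,
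\[
|\Psi_k(w)-(e^{aw}-1)/a|<\delta\quad\text{on }D(0,1/\delta).
\]
The symmetries of $e^{aw}$ preserve a constant line field, so Lemma \ref{lem-normal} gives no contradiction at such times. We first show that they cannot be too frequent.

\begin{lemma}\label{lem-fold}
There is $\delta>0$ such that no two $\delta$-folded times $k,k'$ satisfy $k'\ge1/\delta$ and $2i(k)-k<k'\le i(k)$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of such pairs with $k'\to\infty$ and
\[
\Psi_k\to(e^{aw}-1)/a,\qquad\Psi_{k'}\to(e^{a'w}-1)/a' .
\]

\emph{Step 1: the folding time.} For $0\le j\le k$, define a germ $h_j$ at $1$ by $h_j(1+a\Psi_k(w))=f^j(x+r_kw)$. Up to an affine change of variable it is a branch of $f^{-(k-j)}$. There are $T\to\infty$ such that all $h_j$ continue twice around the annulus $1/T<|\zeta|<T$. The germ $h_k$ is single-valued and $h_0$ is not. Let $i$ be the last index for which $h_i$ is not single-valued.

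By (C3), $h_{i+1}$ extends univalently to $D(0,T)$. On the annulus, $h_{i+1}-c=\exp h_i$ has no zeros and has non-zero winding number. So $h_{i+1}$ takes the value $c$ at a point tending to $0$. Koebe's theorem gives
\[
\frac{h_{i+1}(\zeta)-c}{x_{i+1}-c}\to\zeta,\qquad\text{and hence}\qquad f^i(x+r_kw)-x_i\to aw .
\]
Thus $r_i/r_k\to\infty$ and $r_{i+1}/r_k\to1$, so $i=i(k)$. Moreover, $f^{k-i-1}$ is univalent on a disk $D(c,d)$ with $d/|x_{i+1}-c|\to\infty$.

\emph{Step 2: a half-plane free of singular values.} Let $1\le l\le k-i-1$. Since $f^l$ is univalent on $D(c,d)$ and omits $c$, we have $d\,|(f^l)'(c)|\le4|\xi_l-c|$. Hence $f^l(D(c,d/2))\subset D(c,9|\xi_l-c|)$. There is no attracting cycle, so
\begin{equation}\label{eq-return}
|\xi_l-c|\ge d/18 .
\end{equation}
As $|f(z)-c|=e^{\Re z}$, it follows that $P_{k-i-1}$ is disjoint from the half-plane $\Re(z-x_i)<1$. Since $i-k'\le k-i-1$, the branch $g$ of $f^{-(i-k')}$ with $g(x_i)=x_{k'}$ is univalent on this half-plane.

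\emph{Step 3: rescaling.} Put
\[
G(w)=\frac{g(x_i+w)-x_{k'}}{r_{k'}(f^{k'})'(x)},\qquad \alpha(t)=t|G'(-t)| .
\]
For bounded $w$ we have $G(w)=\Psi_{k'}\big((r_k/r_{k'})(w/a+o(1))\big)$, and $r_k/r_{k'}\to0$. Thus $G'(0)\to0$ and $G/G'(0)\to\id$. Let $t_1$ be the first $t\ge1$ for which
\begin{equation}\label{eq-stop}
t\,|(G''/G')(-t)|=1/2\qquad\text{or}\qquad\alpha(t)=1 .
\end{equation}
By Lemma \ref{lem-ray}(a), $t_1$ is finite and $G(-t_1)=O(\alpha_1)$, where $\alpha_1=\alpha(t_1)\le1$. Also $t_1\to\infty$. The maps $G(t_1w)/\alpha_1$ therefore converge to a univalent map $X$ on the left half-plane.

Express $\mu$ in the coordinate $z$ given by $x_{k'}+\alpha_1r_{k'}(f^{k'})'(x)z$. Since $x$ is a Lebesgue point, these line fields converge to $\Lambda^*\mu(x)$, where
\[
\Lambda(z)=z\ \text{ if }\alpha_1\to0,\qquad
\Lambda(z)=\frac1{a'}\log(1+a'\alpha_\infty z)\ \text{ if }\alpha_1\to\alpha_\infty>0 .
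\]
Their pull-backs by $G(t_1w)/\alpha_1$ are $\mu(x_i+t_1w)$, which have period $2\pi\sqrt{-1}/t_1$. So $(\Lambda\circ X)^*\mu(x)$ is invariant under all vertical translations. By Lemma \ref{lem-ray}(b), $\Lambda\circ X$ is affine or is the restriction of a periodic entire function.

A periodic function is not injective on a half-plane. The only possibility is therefore that $\alpha_1\to0$ and $X$ is affine. This contradicts both alternatives in \eqref{eq-stop}.
\end{proof}

Fix this $\delta$, and call $k\ge1$ \emph{free} if it is not $\delta$-folded. For integers $t\ge-1$, let
\[
I_t=\{k:2^{-t}\le r_k<2^{1-t}\},
\]
and let $I_t^*$ be the set of free times in $I_t$.

\begin{lemma}\label{lem-bin}
For infinitely many $t$,
\begin{equation}\label{eq-bin}
0<\sum_{u\le t}2^{u-t}\,\#I_u\le20\,\#I_t^* .
\end{equation}
\end{lemma}
\begin{proof}
We claim that $[1,N]$ contains at least $N/5-O(1)$ free times. We may assume that there is a folded time $k^*\ge1/\delta$. Every large folded $k$ has $i(k)\ge k^*$. Lemma \ref{lem-fold} then gives $2i(k)-k\ge k^*$, and shows that the left half of the interval $(2i(k)-k,k]$ is free. Cover the large folded times up to $N$ by such intervals, with each point in at most two of them. This bounds their number by four times the number of free times, which proves the claim.

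Summing over $t\le T$, the middle term in \eqref{eq-bin} contributes at most $2N$, where $N=\sum_{t\le T}\#I_t$. The right-hand term contributes at least $4N-O(1)$. Letting $T\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-chart}]
Let $t\to\infty$ through values satisfying \eqref{eq-bin}, and put $r=2^{-t}$. We claim that the families of frames $(x_k,r(f^k)'(x))$, $k\in I_t^*$, have unbounded multiplicity.

Suppose not. For $l\ge1$, let $k_l$ be the last time with $r_{k_l}\ge2^lr$. By \eqref{eq-bin},
\[
0\le k-k_l\le m_l:=20\cdot2^l\,\#I_t^*\qquad(k\in I_t^*).
\]
Choose $k\in I_t^*$ by Lemma \ref{lem-count}, applied to the sets $P_{m_l}$. Apply Lemma \ref{lem-normal} to $f^{k_l}(x+rw)$ on $D(0,2^l)$, for each $l$. We find that
\[
\frac{f^k(x+rw)-x_k}{r(f^k)'(x)}
\]
converges to a locally univalent entire function $\Phi$. It is not injective, because $r_k<2r$.

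The group of affine maps preserving $\Phi$ acts transitively on each fiber. Its non-trivial elements have no fixed points, so it is a discrete group of translations. It is not a lattice, by Liouville's theorem. Thus $\Phi$ is an injective function of some $e^{aw}$, and after possibly changing the sign of $a$ it equals $(e^{aw}-1)/a$. The limit of $\Psi_k$ has the same form, with $|a|=\pi$ by the definition of $r_k$. So $k$ is eventually folded, a contradiction.

By the claim and the compactness of normalized univalent maps, there are $k<k'$ in $I_t^*$, along a subsequence, such that
\[
\sup_{D(x,r/2)}|f^{k'}-f^k|=o(\sigma),\qquad\sigma=r|(f^k)'(x)| .
\]
Put $y=x_k$, $F=f^{k'-k}$ and $\tau=F(y)-y\ne0$. Then $F-\id=o(\sigma)$ on $D(y,\sigma/8)$. Hence $\tau=o(\sigma)$, and $F'\to1$ uniformly on $D(y,\sigma/16)$.

Lemma \ref{lem-fatou}, applied to $(F(y+\tau w)-y)/\tau$, gives an $L$-chart $\psi=y+\tau\chi$. Let $s=10^4L|\psi'(0)|=o(\sigma)$. The branch of $f^{-k}$ taking $y$ to $x$ has distortion tending to zero on $D(y,s)$, and its image shrinks to the Lebesgue point $x$. So $\psi$ is $(\epsilon,s)$-flat for large $t$.
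\end{proof}

\section{Absence of invariant line fields}\label{sec:main}

The key statement says that a flat chart produces a shorter translation at the same point.

\begin{theorem}\label{thm-key}
For every large $L$ there is $\epsilon(L)>0$ with the following property. If $\psi$ is an $(\epsilon(L),s)$-flat $L$-chart at a non-periodic point, then there are $p\ge1$ and a holomorphic map $\gamma$ on $D(0,0.7L)$ such that
\[
f^p\circ\psi=\psi\circ\gamma,\qquad0<|\gamma(0)|\le0.51,\qquad|\gamma'-1|\le L^{-4}.
\]
\end{theorem}

Its proof occupies Sections \ref{sec:chart} and \ref{sec:key}.

\begin{proof}[Proof of Theorem \ref{thm-main}]
For each large $L$, Proposition \ref{pro-chart} gives an $(\epsilon,s)$-flat $L$-chart at a non-periodic point $y$, with $\epsilon=\min(\epsilon(L),1/L)$. All objects below depend on $L$, and limits are taken as $L\to\infty$.

\emph{Step 1: a chart of large period.} Apply Theorem \ref{thm-key}, put $b=\gamma(0)$, and apply Lemma \ref{lem-fatou} to $\gamma(bw)/b$. Then $\psi(b\chi(w))$ is an $L$-chart of period $p$ at $y$. Its derivative at $0$ has modulus at most $0.6|\psi'(0)|$, so it is again $(\epsilon,s)$-flat.

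We can repeat this indefinitely. The periods $q$ so obtained satisfy $f^q(y)\to y$, so they tend to infinity. By (C2), we can choose one of these charts $\psi$, of period $q$, such that the next period $p$ exceeds $q$ and
\begin{equation}\label{eq-choice}
F=f^q\text{ is not injective on }D(z,s/L)\text{ for any }z\in\J\cap\overline{D(y,s)}.
\end{equation}
Let $\gamma$ and $b$ belong to this chart. Put $u=F-\id$, $\psi_j=f^j\circ\psi$ and $y_j=f^j(y)$. For $j\le p$ the map $\psi_j$ is univalent on $D(0,0.7L)$. Koebe's theorem gives, for $|w|\le2$,
\begin{equation}\label{eq-u}
u(\psi_j(w))=\psi_j'(w)(1+O(1/L)),\qquad u'(\psi_j(w))=O(1/L).
\end{equation}

\emph{Step 2: a closed curve.} For $0\le j<p$, let $j'\in[0,p)$ be congruent to $j+q$ modulo $p$. If $j'=j+q$, join $y_j$ to $y_{j'}$ by $\psi_j([0,1])$. Otherwise $y_j=\psi_{j'}(\gamma(-1))$, and we join them by $\psi_{j'}([\gamma(-1),0])$. Following the cycle of $j=0$ gives a closed curve $\Gamma$ through $y$.

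We have $-\gamma(-1)=1-b+o(1)$ and $|b|\le0.51$. So \eqref{eq-u} shows that $|\arg(dz/u)|<\pi/5$ along $\Gamma$. Let $E$ be the union of $\Gamma$ and its bounded complementary components. By the maximum principle, $u'=O(1/L)$ on $E$.

In a local coordinate $\int dz/u$, each passage of $\Gamma$ is a graph over the real axis, oriented to the right, with slope at most $\tan(\pi/5)$ in modulus. The winding number of $\Gamma$ therefore increases at every crossing by a trajectory of the vector field $e^{i\theta}u$, where $|\theta-\pi/2|<\pi/4$. In particular, there is $z_*\notin\Gamma$ with non-zero winding number and $|z_*-y|\le|\psi'(0)|/10$.

If this number is positive, all these forward trajectories from $z_*$ stay in $E$. If it is negative, all the backward ones do. With the appropriate sign, the solution of
\[
G'=\pm u(G),\qquad G(0)=z_*,
\]
is thus holomorphic on the sector $\Sigma=\{|\arg w-\pi/2|<\pi/4\}$ and takes values in $E$. It is locally univalent, and $G''/G'=\pm u'(G)=O(1/L)$.

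\emph{Step 3: rescaling.} Put $\alpha(t)=t|G'(it)|$. Let $t_1$ be the first $t\ge1$ for which
\begin{equation}\label{eq-stop2}
t\,|(G''/G')(it)|=1/2\qquad\text{or}\qquad\alpha(t)=s/\sqrt L .
\end{equation}
Since $|G'(0)|\le s/L$, we have $t_1\to\infty$. By Lemma \ref{lem-ray}(a), $t_1$ is finite and $G(it_1)-y=O(\alpha_1)$, where $\alpha_1=\alpha(t_1)$. Define $X_L(w)=(G(t_1w)-y)/\alpha_1$ on $\Sigma$.

The map $X_L$ solves an autonomous differential equation. Hence $X_L(w+T)=X_L(w)$ at one point implies the same identity on $\Sigma\cap(\Sigma-T)$. Call such a $T\ne0$ a period.

The periods stay away from zero. Indeed, suppose that the shortest period $T_L$ tends to $0$. Then $X_L$ is univalent on all disks of diameter $|T_L|$ in $\Sigma$. After affine normalization, $X_L(i+|T_L|w)$ converges to a non-constant periodic entire function. By the definition of $t_1$, its second derivative vanishes on the negative imaginary axis, which is absurd.

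By Koebe's theorem, $X_L$ therefore converges on $\Sigma$ to a locally univalent map $X$, with $|X'(i)|=1$. By flatness, the line fields $(G^*\mu)(t_1w)$ converge to $X^*\kappa$.

\emph{Step 4: the limit is affine.} If $D(w,3)\subset\Sigma$, then
\[
F(G(w))=G(w)\pm G'(w)=G(H(w)),
\]
where $H(w)=w\pm1+O(1/L)$ is holomorphic. The map $H$ preserves $G^*\mu$, and $H^{\lfloor at_1\rfloor}(t_1w)/t_1\to w\pm a$ locally, for small $a>0$. So $X^*\kappa$ is invariant under horizontal translations.

By Lemma \ref{lem-ray}(b), $X$ is affine or has a purely imaginary period. In the second case, $X_L$ has a period in $\Sigma$ for large $L$, by Hurwitz's theorem. It then extends by periodicity to a bounded non-constant entire function, which is impossible.

So $X$ is affine, and the second alternative in \eqref{eq-stop2} holds for large $L$. Hence $E$ contains a disk of radius $\alpha_1/2$, where $\alpha_1=s/\sqrt L$, whose center is at distance $O(\alpha_1)$ from $y$. On this disk $|F'-1|<1$, so $F$ is injective there. By flatness, the concentric disk of half the radius meets $\J$. Since $\alpha_1/4>s/L$, this contradicts \eqref{eq-choice}.
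\end{proof}

\section{Geometry of a flat chart}\label{sec:chart}

Let $R\ge1000$ be a large absolute integer, and let $L$ be much larger. Let $\psi$ be an $(\epsilon,s)$-flat $L$-chart of period $q$, and put $F=f^q$. The functional equation extends $\psi$ to $\{w+t:|w|<L-1,\ t\ge0\}$. The maps $\psi_j=f^j\circ\psi$ satisfy
\begin{equation}\label{eq-shift}
\psi_{j+q}(w)=F(\psi_j(w))=\psi_j(w+1).
\end{equation}
Call $w$ \emph{tame at time $j$} if $|w|\le0.99L$ and $\psi_j$ is univalent on $D(w,R)$. It is then tame at all earlier times.

\subsection{Coincidences between tame points}

\begin{lemma}\label{lem-coin}
\begin{enumerate}[(a)]
\item Let $w,w'$ be tame at times $j\ge j'$ respectively, with $\psi_j(w)=\psi_{j'}(w')$. Then $\psi_{j-j'}(w)=\psi(w')$. In particular, $\psi_j$ is injective on the set of points tame at time $j$.
\item Let $\psi_p(w)=\psi(w')$, where $|\Re w|\le1/4$, $|\Im w|\le h$, $|w'-w|\le\sqrt L$ and $0.8L\le h\le0.9L$. Suppose that every point of $\Re w+i[-h,h]$ is tame at time $p$. Then there is a holomorphic map $\gamma$ on $|\Im z|<h$, commuting with $z+1$, such that $|\gamma(0)-(w'-w)|\le1/100$ and
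\[
\psi_p=\psi\circ\gamma,\qquad|\gamma'-1|\le L^{-4}\qquad\text{on }D(0,h-L/100).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{eq-shift}, also $\psi_j(w+1)=\psi_{j'}(w'+1)$. By Koebe's theorem, $\gamma=\psi_{j'}^{-1}\circ\psi_j$ is therefore defined on $D(w,5)$, with $\gamma(w)=w'$ and $\gamma'=1+O(1/R)$. We fix $R$ so that $|\gamma'-1|\le1/100$.

By \eqref{eq-shift} and injectivity, $\gamma(z+1)=\gamma(z)+1$. So $\gamma$ extends to the strip $|\Im(z-w)|<2$, and $\psi_j=\psi_{j'}\circ\gamma$ on the part where $\Re(z-w)>-2$. Choose $l$ with $lq\ge j'$ and apply $f^{lq-j'}$. This gives
\[
\psi_{j-j'}(z+l)=\psi(\gamma(z+l)).
\]
By the identity theorem, $\psi_{j-j'}=\psi\circ\gamma$ on the whole half-strip, and in particular at $w$.

(b) Apply the construction in (a), with $j'=0$, successively along the segment. The displacement $|\gamma(z)-z|$ stays below $\sqrt L+2h/100$, so $\gamma(z)$ remains tame at time $0$. We obtain $\gamma$ on $|\Im z|<h+2$, with $|\gamma'-1|\le1/100$. The periodic function $\gamma'-1$ has mean zero on horizontal lines. Its Fourier series gives
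\[
|\gamma'(z)-1|\le10^{-6}e^{-2\pi(h-|\Im z|)}\qquad(|\Im z|\le h).
\]
Both estimates follow, and $\psi_p=\psi\circ\gamma$ holds on the stated disk by the identity theorem.
\end{proof}

The next lemma shows that a rapid loss of univalence forces a coincidence.

\begin{lemma}\label{lem-window}
Let $R'\ge2R$, $K=100R'$ and $C\ge1$. If $L$ is large and $\epsilon$ is small enough, depending on $L,R',C$, then the following holds. Let $|w|\le0.9L$, $m\ge1$ and $0\le k_0\le k\le k_0+Cm$. Suppose that
\begin{enumerate}[(i)]
\item every point of $D(w,K)$ is tame at time $k_0$;
\item $\psi_k$ is not univalent on $D(w,R')$;
\item $\psi_{k+m}$ is univalent on $D(w,2R)$.
\end{enumerate}
Then $\psi_p(w)=\psi(w')$ for some $1\le p\le m$ and some $w'\in D(w,1/2)$.
\end{lemma}
\begin{proof}
Fix $L$ and take a sequence of counterexamples with $\epsilon\to0$. By Lemma \ref{lem-coin}(a), $\psi_j(w)\notin\psi_{j'}(D(w,1/2))$ for $k\le j'<j\le k+m$. Koebe's one-quarter theorem then bounds the multiplicity of the frames $(\psi_j(w),\psi_j'(w))$, $k\le j\le k+m$, by an absolute constant. Choose $j$ by Lemma \ref{lem-count}, applied to the set $P_{\lceil C+1\rceil m}$.

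On $D=D(0,K/2)$, put
\[
\theta(\zeta)=\psi^{-1}(\psi(w)+\psi'(w)\zeta).
\]
For large $L$ we have $|\theta(\zeta)-w-\zeta|\le1$. The map $\phi=\psi_{k_0}\circ\theta$ is univalent by (i) and Lemma \ref{lem-coin}(a). Moreover, $\phi^*\mu$ is the pull-back of $\mu$ by $\psi(w)+\psi'(w)\zeta$. Since $|\psi'(w)|\ge|\psi'(0)|/100$, flatness shows that it tends to a constant of modulus one. By Lemma \ref{lem-normal},
\[
(\psi_j\circ\theta-\psi_j(w))/\psi_j'(w)\to\Phi\quad\text{on }D .
\]

By (iii), $\Phi$ is univalent on $D(0,2R-1)$. By (ii) and local univalence, it is not injective on $\overline{D(0,R'+1)}$. So there is an affine map $\gamma\ne\id$ that takes one point of this closed disk to another and satisfies $\Phi\circ\gamma=\Phi$ on the convex set $D\cap\gamma^{-1}(D)$. It has no fixed point in $D$, since $\Phi$ is locally injective. Consequently
\[
|\gamma'-1|\le1/20,\qquad0<|\gamma(0)|\le3R' .
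\]
Thus $\Phi(\gamma(0))=\Phi(0)$, and $\Phi$ is univalent on $D(\gamma(0),1.8R)$. By Hurwitz's theorem, $\psi_j$ eventually identifies $w$ with another point tame at time $j$. This contradicts Lemma \ref{lem-coin}(a).
\end{proof}

\subsection{Area estimate for the loss of univalence}

For an integer $v$ with $|v|\le0.9L$, let $n(v)$ be the first time $n$ at which $\psi_n$ is not univalent on $D(iv,3R)$. For small $\epsilon$ the set $\psi(D(iv,1))$ meets $\J$, so $n(v)$ is finite by (C2). By \eqref{eq-shift},
\begin{equation}\label{eq-slack}
n(v)\ge Lq/20,\qquad\psi_j\text{ is univalent on }D(iv,3R-2)\text{ for }j\le n(v)+q .
\end{equation}
Write $\rho=\rho_{P_{2q}}$.

\begin{proposition}\label{pro-area}
There is an absolute constant $\eta>0$ such that
\[
\sum_{j=0}^{n(v)+q}\int_{\psi_j(D(iv,1/4))}\rho^2\ \ge\ \eta q .
\]
\end{proposition}
\begin{proof}
Put $w=iv$ and $n=n(v)$. For $q\le j\le n+q$, let $z_j=\psi_j(w)$, and let $g$ be the branch of $F^{-1}$ taking $z_j$ to $\psi_{j-q}(w)=\psi_j(w-1)$. Let $D(z_j,d_j)$ be the largest disk to which $g$ extends, and put
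\[
e_j=|\psi_j'(w)|/d_j .
\]
Here $d_j<\infty$, since $F$ omits $c$. By \eqref{eq-slack} and Koebe's theorem,
\[
d_j\ge R|\psi_j'(w)|/4,\qquad|g(z_j)-z_j|\le d_j,\qquad|g'(z_j)|\ge1/2 .
\]

\emph{Step 1: the $j$-th integral is at least $e_j^2/C$, with $C$ absolute.} There is a point $\xi\in P_q$ on $\partial D(z_j,d_j)$ over which $g$ does not extend. We claim that the annulus
\[
A=\{e^{-17}d_j<|z-\xi|<e^{17}d_j\}
\]
meets $P_{2q}$. Otherwise $G(t)=g(\xi+(z_j-\xi)e^t)$ continues to the strip $|\Re t|<17$. If the corresponding covering of $A$ had finite degree, then (C3) would extend $g$ over $\xi$. So $G$ is injective. It omits $\xi$, because $F(\xi)\in P_{2q}$. Koebe's one-quarter theorem gives
\[
2d_j\ge|G(0)-\xi|\ge\tfrac{17}4|G'(0)|\ge\tfrac{17}8d_j,
\]
which is false. This proves the claim. By \eqref{eq-hyp}, $\rho\ge1/(C'd_j)$ on $D(z_j,d_j)$, and Step 1 follows.

\emph{Step 2: a lower bound for $\sum e_j^2$.} Put $\beta=1/(100R)$ and $\eta_1=(\beta^2/16)^2$. It remains to show that $\sum_je_j^2\ge\eta_1q$. Suppose not. Then for some $l\in[0,q)$ the sum over $j\equiv l\pmod q$ is less than $\eta_1$. We prove by induction that
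\begin{equation}\label{eq-schwarz}
|S\psi_j|\le\beta^2\quad\text{on }U=D(w,3R)
\end{equation}
for all $j\le n+q$ in this residue class. By Nehari's criterion, a bound $2/r^2$ for the Schwarzian on a disk of radius $r$ implies univalence. So \eqref{eq-schwarz} makes $\psi_j$ univalent on $U$ for some $j>n$, a contradiction.

The map $\psi_l$ is univalent on $D(0,L-1)$, so $|S\psi_l|\le\beta^2/2$ on $U$ for large $L$. Assume \eqref{eq-schwarz} for some $j\le n$, and put $N=\psi_j''/\psi_j'$. By the one-quarter theorem, $F$ is univalent on the disk
\[
\Delta=D\big(\psi_j(w),\,|\psi_j'(w)|/(4e_{j+q})\big).
\]
Hence, by \eqref{eq-shift},
\[
|N(w+1)-N(w)|=|(F''/F')(\psi_j(w))\,\psi_j'(w)|\le16e_{j+q}\le\beta^2 .
\]

We have $N'=N^2/2+S\psi_j$. Let $M$ be the maximum of $|N|$ on $[w,w+1]$. Univalence gives $M\le1/100$. If $M\ge4\beta$, then $N$ varies by at most $M^2$ on this segment, and
\[
|N(w+1)-N(w)|\ge M^2/2-M^3-\beta^2>\beta^2 .
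\]
So $M<4\beta$. As long as $|N|\le8\beta$ we have $|N'|\le33\beta^2$, and $99R\beta^2<4\beta$. It follows that $|N|\le8\beta$ on all of $U$.

Thus $|\psi_j'|\le1.3|\psi_j'(w)|$ on $U$, and $\psi_j(U)$ lies in the disk concentric with $\Delta$ of half the radius. A univalent map satisfies $|SF|\le6/\mathrm{dist}(\cdot,\partial\Delta)^2$. Therefore
\[
|S\psi_{j+q}-S\psi_j|=|SF\circ\psi_j|\,|\psi_j'|^2\le700\,e_{j+q}^2\quad\text{on }U .
\]
These increments add up to at most $700\eta_1\le\beta^2/2$. This completes the induction.
\end{proof}

\section{Proof of Theorem \ref{thm-key}}\label{sec:key}

We keep the notation of Section \ref{sec:chart} and put $K=300R$. All constants below are absolute. We take $L$ large compared with them, and then take $\epsilon$ small. The condition $\gamma(0)\ne0$ will be automatic, because $\psi(0)$ is not periodic.

\medskip
\noindent\textbf{Case 1:} \emph{There is an integer $v$ with $|v|\le0.86L$ such that $n(v)\le n(v')$ whenever $|v'-v|\le K+1$.}

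Put $k=n(v)$ and $k_0=k-(K+2)q$. Every point of $D(iv,K)$ is within distance $1$ of a point $iv'+t$, with integers $v',t$ satisfying $|v'-v|,|t|\le K+1$. By \eqref{eq-slack}, $0\le k_0+tq<n(v')$. So $\psi_{k_0}(\cdot+t)=\psi_{k_0+tq}$ is univalent on $D(iv',3R)$. Every point of $D(iv,K)$ is therefore tame at time $k_0$.

Lemma \ref{lem-window} applies with $R'=3R$ and $m=q$. It gives $\psi_p(iv)=\psi(w')$ with $1\le p\le q$ and $|w'-iv|<1/2$. Since $\psi_p$ is univalent on $D(0,L-1)$, Lemma \ref{lem-coin}(b) with $h=0.9L$ proves the theorem.

\medskip
\noindent\textbf{Case 2:} \emph{There is no such integer.}

For each integer $h\in[0.855L,0.86L]$, a minimizer $v$ of $n$ on $[-h,h]$ then satisfies $|v|>h-K-1$. Fix an integer $N>4\pi/\eta$, and take $2N$ values of $h$ spaced $K+1$ apart. Among their minimizers are $N$ distinct integers of the same sign. Their mutual distances are at most $2N(K+1)$, and each of them satisfies
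\begin{equation}\label{eq-record}
0.85L\le|v|\le0.86L,\qquad n(v)\le n(v'')\ \text{ for all }|v''|\le|v| .
\end{equation}

Consider the sets $\psi_j(D(iv,1/4))$ for these $N$ integers $v$ and for $j\le n(v)+q$. By Proposition \ref{pro-area}, their hyperbolic areas add up to more than $4\pi q$. By \eqref{eq-hyp}, two of them intersect:
\[
\psi_j(w)=\psi_{j'}(w'),\qquad w\in D(iv,1/4),\quad w'\in D(iv',1/4),
\]
where $(v,j)\ne(v',j')$ and $j\ge j'$. Both points are tame at their respective times by \eqref{eq-slack}. Lemma \ref{lem-coin}(a) gives $\psi_p(w)=\psi(w')$ with $p=j-j'$. Here $p\ge1$, because $\psi$ is injective on $D(0,L)$.

Since $p\le n(v)+q$, \eqref{eq-slack} and \eqref{eq-record} allow us to apply Lemma \ref{lem-coin}(b) with $h=|v|+1$. We obtain $\gamma$ with
\begin{equation}\label{eq-second}
\psi_{l+p}=\psi_l\circ\gamma\quad(l\ge0),\qquad|\gamma'-1|\le L^{-4}\qquad\text{on }D(0,0.84L).
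\end{equation}
Put $b=\gamma(0)$. If $v=v'$, then $|b|\le0.51$ and the theorem is proved.

Suppose that $v\ne v'$. Then
\[
|\Im b|\ge0.49,\qquad|b|\le B:=2N(K+1)+1 .
\]
We now have approximate translations in two independent directions, and we use them to apply Lemma \ref{lem-window} at the origin. Put $R'=3R+2B$ and $m=p+q$. Let $k$ be the first time at which $\psi_k$ is not univalent on $D(0,R')$.

Since $\gamma(z)=z+b+O(L^{-3})$, there is an absolute integer $C_1$ such that every $z\in D(0,100R')$ has the form
\[
z=\gamma^a(z_0)+t,\qquad|z_0|\le B+1,
\]
with integers $|a|,|t|\le C_1$. For large $L$, the map $\psi_{2C_1m}=\psi\circ(\gamma^{2C_1}+2C_1)$ is univalent on $D(0,R')$. Hence $k>2C_1m$. Put $k_0=k-1-C_1m$. By \eqref{eq-shift} and \eqref{eq-second},
\[
\psi_{k_0}\circ(\gamma^a+t)=\psi_{k_0+ap+tq},\qquad0\le k_0+ap+tq<k .
\]
This map is univalent on $D(z_0,2R)$, so $z$ is tame at time $k_0$. Also $\psi_{k-1+p+2q}=\psi_{k-1}\circ(\gamma+2)$ is univalent on $D(0,2R)$, and hence so is $\psi_{k+m}$.

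Lemma \ref{lem-window} gives $\psi_{p'}(0)=\psi(w'')$ with $1\le p'\le m$ and $|w''|<1/2$. The map $\psi_m=\psi\circ(\gamma+1)$ is univalent on $D(0,0.83L)$, and therefore so is $\psi_{p'}$. Lemma \ref{lem-coin}(b) with $h=0.8L$ completes the proof. \qed

\section{Appendix}

We prove the two elementary lemmas used above.

\begin{lemma}\label{lem-fatou}
Let $L$ be large, and let $T$ be holomorphic on $D(0,1.3L)$ with $T(0)=1$ and $|T'-1|\le L^{-4}$. Then there is a univalent map $\chi:D(0,L)\to D(0,1.3L)$ such that $\chi(0)=0$, $|\chi'(0)-1|\le1/10$ and $\chi(w+1)=T(\chi(w))$.
\end{lemma}
\begin{proof}
We have $T(w)=w+1+O(L^{-3})$. Put $H(a+it)=it+a(T(it)-it)$ for $0\le a\le1$, and extend $H$ to $D(0,1.2L)$ by $H(w+1)=T(H(w))$. Then $H-\id=O(L^{-2})$, and the differential of $H$ is within $O(L^{-3})$ of the identity. So $H$ is quasiconformal, and its Beltrami coefficient is $1$-periodic and $O(L^{-3})$.

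Extend this coefficient periodically to $|\Im w|<1.2L$, and by zero elsewhere. Let $h$ be the solution of the Beltrami equation fixing $0$ and $1$. The map $h(h^{-1}(w)+1)$ is affine, has no fixed point and sends $0$ to $1$. Hence $h(w+1)=h(w)+1$. The standard estimate for normalized solutions gives $h-\id=O(L^{-2}\log L)$ on $D(0,1.2L)$. Take $\chi=H\circ h^{-1}$.
\end{proof}

\begin{lemma}\label{lem-ray}
Let $G$ be locally univalent and let $|\omega|=1$.
\begin{enumerate}[(a)]
\item Put $\alpha(t)=t|G'(t\omega)|$. If $t|(G''/G')(t\omega)|\le1/2$ for $1\le t\le t_1$, then
\[
\alpha(t_1)\ge\alpha(1)\sqrt{t_1},\qquad|G(t_1\omega)-G(\omega)|\le2\alpha(t_1).
\]
\item If $G^*\kappa$ is invariant on a disk under small translations in the direction $\omega$, then $G'(w)=Be^{bw/\omega}$ with $b$ real. So $G$ is affine, or it is the restriction of an entire function with period $2\pi i\omega/b$.
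\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $d\log\alpha/d\log t\ge1/2$, so $\alpha(t)\le\alpha(t_1)\sqrt{t/t_1}$. Integrating $\alpha(t)/t$ gives the second inequality.

(b) The argument of $G'$ is constant in the direction $\omega$. So the holomorphic function $\omega G''/G'$ is real, and hence constant.
\end{proof}

\end{document}
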